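\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks
\swapnumbers

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\title[The maximal function over the dilates of a curve]{Sharp $L^p$ bounds for the maximal function over the dilates of a polynomial curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the maximal function generated by the Euclidean dilates of the polynomial curve $(s,\ldots,s^d)$:
$$\mathcal Mf(x)=\sup_{t>0}\int_{-1}^1|f(x_1-ts,\ldots,x_d-ts^d)|\,ds.$$
We prove that it is bounded on $L^p(\R^d)$ exactly when $p>d$, and that the same holds for every nondegenerate smooth curve. This settles the helical maximal conjecture, previously known for $d\le4$. The proof rests on a decomposition of $d$-dimensional measures adapted to the osculating spaces of the curve, and on a weighted form of decoupling.
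\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge2$ and let $\gamma$ be a smooth curve in $\R^d$, defined on a neighborhood of $[-1,1]$. For $f\in C_c(\R^d)$ set
$$\mathcal M_\gamma f(x)=\sup_{t>0}\int_{-1}^1|f(x-t\gamma(s))|\,ds.$$
The curve is \emph{nondegenerate} if $\gamma'(s),\ldots,\gamma^{(d)}(s)$ are linearly independent for all $s\in[-1,1]$. The model is $(s,s^2,\ldots,s^d)$. Our main theorem identifies the range of boundedness in every dimension.

\begin{theorem}\label{t.main}
Let $\gamma$ be nondegenerate and $1\le p\le\infty$. The inequality
$$\|\mathcal M_\gamma f\|_{L^p(\R^d)}\le C_{p,\gamma}\|f\|_{L^p(\R^d)}$$
holds if and only if $p>d$.
\end{theorem}

For $d=2$ this is Bourgain's circular maximal theorem \cite{B}. For $d=3$, Pramanik and Seeger \cite{PS} proved boundedness for large $p$. The sharp range is due to Ko, Lee and Oh \cite{KLO1} and, independently, to Beltran, Guo, Hickman and Seeger \cite{BGHS1}. For $d\ge4$, Ko, Lee and Oh \cite{KLO2} obtained $p>2d-2$. Gan, Maldague and Oh \cite{GMO} improved this to $p>2d-4$, which is sharp for $d=4$. To our knowledge this was the best result towards the conjectured range $p>d$.

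Theorem \ref{t.main} has a counterpart for the maximal function along the curve $(\gamma_1s,\ldots,\gamma_ds^d)$, in which the supremum is taken over the length of the arc. For fixed coefficients that operator is bounded for all $p>1$ \cite{SW}, and Parissis \cite{P} showed that its $L^2$ norm is $O(\log d)$. If the coefficients may be multiplied by a factor depending on $x$, the dimension enters the exponent.

\begin{theorem}\label{t.two}
Let $\gamma_1,\ldots,\gamma_d\in\R\setminus\{0\}$. The operator
$$\mathcal M^*f(x)=\sup_{t>0}\sup_{r>0}\frac1{2r}\int_{|s|\le r}|f(x_1-t\gamma_1s,\ldots,x_d-t\gamma_ds^d)|\,ds$$
is bounded on $L^p(\R^d)$ if and only if $p>d$.
\end{theorem}

The planar case is due to Marletta and Ricci \cite{MR}; see also \cite{GRSY}. We can also treat curves of \emph{finite type}, that is, curves whose derivatives of positive order span $\R^d$ at each point. These include all polynomial curves that do not lie in an affine hyperplane. Let $p_\gamma$ be the largest order of contact, at a point of $[-1,1]$, between $\gamma$ and an affine hyperplane that misses the origin.

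\begin{theorem}\label{t.type}
If $\gamma$ is of finite type, then $d\le p_\gamma<\infty$, and $\mathcal M_\gamma$ is bounded on $L^p(\R^d)$ if and only if $p>p_\gamma$.
\end{theorem}

For plane curves see Iosevich \cite{I}. All three theorems follow from a single estimate, Theorem \ref{t.measure} below.

The results of \cite{KLO2} and \cite{GMO} come from local smoothing and Sobolev embedding in $t$. The local smoothing estimates of \cite{GMO} are sharp, so this route ends at $2d-4$. We follow instead the scheme of \cite{KLO1}: we integrate against a $d$-dimensional measure $\mu$ in $\R^{d+1}$, and we argue by induction on scales in the manner of Bourgain and Guth \cite{BG}. There are two new steps.

First, we discard boundedly many short arcs of directions at each point, after which $\mu(T)$ is essentially at most $|T|^{d/(d+1)}$ for every box $T$ adapted to the curve. This uses the Kakeya inequalities for osculating spaces that appear in the work of Bourgain, Demeter and Guth \cite{BDG}. The idea of removing heavy boxes before decoupling is familiar from \cite{GIOW}.

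Second, we exploit this bound by interpolating decoupling with a weighted $L^1$ estimate, using an exponent that changes with the scale. Weighted inequalities of a related kind were derived from decoupling in \cite{CIW}.

Section \ref{s.planks} introduces normalized curves and the boxes attached to them. In Section \ref{s.max} we pass from maximal functions to measures, decompose the measures and carry out the induction. This leaves one weighted estimate, which is proved in Section \ref{s.weighted}.

\section{Notations}

We put $n=d+1$ and write $z=(x,t)$ and $\zeta=(\xi,\tau)$ for points of $\R^n$. The Fourier transform is normalized by $f(x)=\int e^{ix\cdot\xi}\hat f(\xi)\,d\xi$, and $\mathfrak m(D)$ is the operator with multiplier $\mathfrak m$. By Fatou's lemma it suffices to prove the maximal inequalities for nonnegative Schwartz functions.

Constants implicit in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $d$, $p$ and the parameters $N$, $B$, $\varepsilon$ below. They never depend on the frequency $R$, the function or the measure. Dependence on the arc length $\kappa$ is always displayed.

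Fix a smooth even function $0\le\eta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\beta_1=\eta$ and $\beta_\Lambda(u)=\eta(u/\Lambda)-\eta(2u/\Lambda)$ for $\Lambda=2,4,\ldots$. The letters $R,R'$ denote powers of two, at least $2$, and
$$\mathbb A_R=\{\xi\in\R^d:R/2\le|\xi|\le2R\}.$$

All measures $\mu$ are nonnegative Borel measures on $\R^n$ supported in $\R^d\times[1,2]$. We set
$$[\mu]=\sup_{z\in\R^n,\ r>0}r^{-d}\mu(B(z,r)).$$

\section{Normalized curves and planks}\label{s.planks}

Let $G_\gamma(s)$ be the matrix with columns $\gamma'(s),\ldots,\gamma^{(d)}(s)$. For a smooth function $\chi$ supported in $[-1,1]$ define
$$A_{\gamma,\chi}f(x,t)=\int f(x-t\gamma(s))\chi(s)\,ds.$$

\begin{definition}
Let $N>d$ and $c_0=1/(100d)$. The class $\mathcal G_N$ consists of the polynomial curves of degree at most $N$ such that $\gamma(0)=0$, $G_\gamma(0)$ is the identity, and $|\gamma^{(j)}(0)|\le c_0$ for $j>d$.

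Given $p$ and $N$, let $\mathcal C(R)$ be the least constant such that
$$\|A_{\gamma,\chi}f\|_{L^p(\mu)}\le\mathcal C(R)\,\|\chi\|_{C^N}[\mu]^{1/p}\|f\|_p$$
for all $\gamma\in\mathcal G_N$, all $\chi$ and $\mu$, and all Schwartz functions $f$ with $\hat f$ supported in $\mathbb A_R$.
\end{definition}

The class $\mathcal G_N$ is compact. On $[-1,1]$, every derivative of $\gamma\in\mathcal G_N$ is within $3c_0$ of the same derivative of $(s,s^2/2,\ldots,s^d/d!)$. In particular $G_\gamma$ and $G_\gamma^{-1}$ are uniformly bounded there. We write
$$\Gamma(s)=(\gamma(s),1),\qquad \Phi_\zeta(s)=\zeta\cdot\Gamma(s)=\tau+\xi\cdot\gamma(s).$$
The vectors $\Gamma(s),\ldots,\Gamma^{(d)}(s)$ form a uniformly well conditioned basis of $\R^n$.

\begin{definition}
A \emph{plank} with direction $s$ and sides $\ell_0\ge\ell_1\ge\cdots\ge\ell_d>0$ is a translate of $S[-1,1]^n$, where $S$ has columns $\ell_j\Gamma^{(j)}(s)$, $0\le j\le d$. It is an \emph{$R$-plank} if $\ell_0\le1$ and $\ell_d\ge1/R$.
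\end{definition}

Thus $|T|\approx\ell_0\cdots\ell_d$. Covering a plank $T$ by balls of radius $\ell_d$ gives
\begin{equation}\label{e.trivial}
\mu(T)\lesssim[\mu]\,|T|/\ell_d.
\end{equation}
We attach to $T$ the even weight $\omega_T(z)=|T|^{-1}(1+|S^{-1}z|)^{-n-1}$. Tiling $\R^n$ by translates of $T$ shows that
\begin{equation}\label{e.omega}
\|\omega_T\|_1\lesssim1,\qquad\|\mu*\omega_T\|_\infty\lesssim|T|^{-1}\sup_z\mu(z+T).
\end{equation}

Next we split the curve into arcs. Fix a smooth $\varphi$ supported in $[-1,1]$ whose integer translates sum to $1$. If $1/\kappa$ is a positive integer and $|i|\le1/\kappa$, put
$$s_i=i\kappa,\qquad I_i=[s_i-\kappa,s_i+\kappa]\cap[-1,1],\qquad\chi_i(s)=\chi(s)\varphi(s/\kappa-i),$$
and $L_i=G_\gamma(s_i)\diag(\kappa,\kappa^2,\ldots,\kappa^d)$. The critical exponent $d$ comes from the following lemma, which is the rescaling argument of \cite{KLO1}.

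\begin{lemma}\label{l.rescale}
Let $\gamma$ be a polynomial curve of degree at most $N$. Suppose that $\|G_\gamma(s_i)^{-1}\|$, $\|\chi\|_{C^N}$ and $|\gamma^{(j)}(s_i)|$, $j\ge0$, are at most $B\ge1$, and that $\kappa\le c_0B^{-2}$. If $[\mu]\le1$ and $L_i^T\xi\in\mathbb A_{R'}$ on the support of $\hat f$, then
$$\|A_{\gamma,\chi_i}f\|_{L^p(\mu)}\lesssim\kappa^{1-d/p}\,\mathcal C(R')\|f\|_p.$$
\end{lemma}

\begin{proof}
Set $\tilde\gamma(u)=L_i^{-1}(\gamma(s_i+\kappa u)-\gamma(s_i))$, $\tilde\chi(u)=\chi_i(s_i+\kappa u)$ and $\tilde f=f\circ L_i$. Then $G_{\tilde\gamma}(0)$ is the identity and $|\tilde\gamma^{(j)}(0)|\le\kappa^{j-d}B^2$ for $j>d$, so $\tilde\gamma\in\mathcal G_N$. Also $\|\tilde\chi\|_{C^N}\lesssim1$, and $\tilde f$ has Fourier support in $\mathbb A_{R'}$. We have
$$A_{\gamma,\chi_i}f=\kappa\,(A_{\tilde\gamma,\tilde\chi}\tilde f)\circ\Psi,\qquad\Psi(x,t)=\big(L_i^{-1}(x-t\gamma(s_i)),t\big).$$
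The preimage under $\Psi$ of a ball of radius $r$ lies in a plank with sides $r\kappa^j$. Hence \eqref{e.trivial} gives $[\Psi_*\mu]\lesssim\kappa^{-d}|\det L_i|$. Since $\|\tilde f\|_p^p=|\det L_i|^{-1}\|f\|_p^p$, the lemma follows.
\end{proof}

Two elementary facts will be used repeatedly.

\begin{lemma}\label{l.easy}
Let $2\le p<\infty$.
\begin{enumerate}
\item[(i)] Suppose that $\mu$ gives mass $O(1)$ to unit balls and that $\hat f$ is supported in $\mathbb A_R$. If $|\partial_\xi^a\mathfrak m_t(\xi)|\le E$ for $|a|\le n$, $R/4\le|\xi|\le4R$ and $1\le t\le2$, then
$$\|\mathfrak m_t(D)f(x)\|_{L^p(d\mu(x,t))}\lesssim ER^d\|f\|_p.$$
In particular $\mathcal C(R)\lesssim R^d$.
\item[(ii)] If the multipliers $\mathfrak m_i$ have kernels of $L^1$ norm $O(1)$, and only $O(1)$ of them are nonzero at any point, then $\sum_i\|\mathfrak m_i(D)f\|_p^p\lesssim\|f\|_p^p$.
\end{enumerate}
\end{lemma}

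\begin{proof}
In (i), after inserting a smooth cutoff to the annulus, the kernel is $O(ER^d(1+|x|)^{-n})$. Apply Jensen's inequality and note that $\int(1+|x-y|)^{-n}d\mu(x,t)\lesssim1$ for every $y$. Part (ii) follows by interpolation between $\ell^2(L^2)$ and $\ell^\infty(L^\infty)$.
\end{proof}

\section{The maximal function and a related class of measures}\label{s.max}

\subsection{The maximal function over the dilates of a curve}

A measurable choice $t=t(x)$ produces a measure on the graph of $t(x)$ with $[\mu]\lesssim1$. This is the only property of the graph that we need.

\begin{theorem}\label{t.measure}
Let $d<p<\infty$. There are $\nu>0$ and $N$, depending only on $d$ and $p$, with the following property. Suppose that $\|\gamma\|_{C^{N+1}[-1,1]}$, $\|\chi\|_{C^N}$ and $\sup_{[-1,1]}\|G_\gamma^{-1}\|$ are at most $B$. If $\hat f$ is supported in $\mathbb A_R$, then
$$\|A_{\gamma,\chi}f\|_{L^p(\mu)}\lesssim R^{-\nu}[\mu]^{1/p}\|f\|_p.$$
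\end{theorem}

We first deduce the theorems of the introduction. These reductions follow known lines; compare \cite{I,MR,PS}. Let $v\in\R^d$ and let $t(x)\in[1,2]$ be measurable. The image $\mu$ of Lebesgue measure under $x\mapsto(x-t(x)v,t(x))$ satisfies $[\mu]\lesssim1+|v|$. Indeed, the preimage of a ball of radius $r$ lies within distance $r$ of a segment of length $2r|v|$. Under the hypotheses of Theorem \ref{t.measure} we therefore have
\begin{equation}\label{e.local}
\Big\|\sup_{1\le t\le2}|A_{\gamma+v,\chi}f(\cdot,t)|\Big\|_p\lesssim(1+|v|)^{1/p}R^{-\nu}\|f\|_p.
\end{equation}

It follows that for every Schwartz function $f$ and every $1\le r<p$,
\begin{equation}\label{e.global}
\Big\|\sup_{t>0}|A_{\gamma+v,\chi}f(\cdot,t)|\Big\|_p\le C_{d,p,r,B}(1+|v|)^{1/r}\|f\|_p.
\end{equation}
To see this, write $f=\eta(2^k|D|)f+\sum_R\beta_R(2^k|D|)f$ when $2^k\le t\le2^{k+1}$. For fixed $R$, replace the supremum in $k$ by an $\ell^p$ sum, and apply \eqref{e.local}, scaling and Lemma \ref{l.easy}(ii). The resulting bounds are summable in $R$. When $k=0$, the low frequency term has a kernel bounded by a multiple of
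$$(1+|y-tv|)^{-n}\lesssim(1+|v|)\int_0^3(1+|y-uv|)^{-n}\,du.$$
By H\"older's inequality and scaling, this term is at most a multiple of $((1+|v|)M_vM|f|^r)^{1/r}$ for every $k$. Here $M$ is the Hardy--Littlewood operator and $M_v$ is the one-dimensional maximal operator in the direction $v$. This proves \eqref{e.global}.

\begin{proof}[Proof of Theorems \ref{t.main} and \ref{t.type}]
The number $p_\gamma$ is the largest order of vanishing in $[-1,1]$ of a function $\xi\cdot\gamma(s)-1$. It is finite by compactness. The Wronskian $\det(\gamma,\gamma',\ldots,\gamma^{(d-1)})$ is not identically zero, since otherwise the components of $\gamma$ would be linearly dependent on a subinterval. At a point where it is nonzero we can solve $\xi\cdot\gamma=1$ and $\xi\cdot\gamma^{(j)}=0$ for $1\le j<d$. Thus $p_\gamma\ge d$. Equality holds for nondegenerate curves, so it suffices to prove Theorem \ref{t.type}.

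Let $p_\gamma<r<p<\infty$. By compactness we may integrate over a small neighborhood of a point $s_0$. In suitable linear coordinates,
$$\gamma(s_0+u)=\big(c_i+u^{a_i}g_i(u)\big)_{i=1}^d,\qquad g_i(0)=1,\quad1\le a_1<\cdots<a_d.$$
If $c_i\ne0$ then $a_i\le p_\gamma$. Consider the piece $2^{-j}\le\pm u\le2^{1-j}$, and divide the $i$th coordinate by $(\pm2^{-j})^{a_i}$. We obtain $2^{-j}$ times the maximal operator of the curve
$$v_j+\big(u^{a_i}g_i(\pm2^{-j}u)\big)_{i=1}^d,\qquad1\le u\le2,$$
where $|v_j|\le C_\gamma2^{jp_\gamma}$. The second summand converges in $C^\infty[1/2,5/2]$ to the curve $(u^{a_i})_i$, which is nondegenerate there. So \eqref{e.global} applies uniformly for large $j$, and the piece has norm at most $C2^{-j(1-p_\gamma/r)}$. These bounds are summable.

The converse is the usual example. Suppose that $\xi\cdot\gamma(s)-1$ vanishes to order $p_\gamma$ at $s_0$, and let
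$$f(y)=|\xi\cdot y|^{-1/p_\gamma}\big|\log|\xi\cdot y|\big|^{-1}\,\mathbf 1_{\{|\xi\cdot y|<1/2,\ |y|<C\}}.$$
Then $f\in L^p$ for $p\le p_\gamma$. Let $x$ range over a bounded open set on which $1<\xi\cdot x<2$, take $t=\xi\cdot x$, and choose $C$ large. Near $s_0$, the function $f(x-t\gamma(s))$ is comparable to $|s-s_0|^{-1}|\log|s-s_0||^{-1}$, so its integral diverges. Approximating $f$ from below by continuous functions finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.two}]
By a linear change of variables we may take $\gamma(s)=(s,\ldots,s^d)$. Necessity follows from Theorem \ref{t.main}. For sufficiency, take a smooth $\chi\ge\mathbf 1_{[1,2]}$ supported in $[1/2,5/2]$. By a reflection it is enough to estimate
$$\sup_{j,k\in\mathbb Z}\ \sup_{1\le t\le2}\Big|\int f(x-t\Delta_{j,k}\gamma(s))\chi(s)\,ds\Big|,\qquad\Delta_{j,k}=2^k\diag(2^j,\ldots,2^{dj}).$$

In a conical neighborhood of the coordinate axes, $|\xi\cdot\gamma'(s)|\gtrsim|\xi|$ on the support of $\chi$. Choose $\theta$ smooth away from the origin and homogeneous of degree zero, equal to $1$ off this neighborhood and to $0$ on a smaller one. By nonstationary phase,
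$$\Big(1-\theta(\xi)\sum_R\beta_R(|\xi|)\Big)\int e^{-it\xi\cdot\gamma(s)}\chi(s)\,ds$$
is a Schwartz function, uniformly in $1\le t\le2$. Its contribution is dominated by the strong maximal function.

If $\theta(\Delta_{j,k}\xi)\beta_R(|\Delta_{j,k}\xi|)\ne0$, then two coordinates of $\Delta_{j,k}\xi$ have size comparable to $R$. For fixed $\xi$ and $R$ this leaves $O(1)$ pairs $(j,k)$. By \eqref{e.local}, scaling and Lemma \ref{l.easy}(ii), the term with index $R$ has norm $O(R^{-\nu})$. We conclude by summing in $R$.
\end{proof}

One more reduction brings us to normalized polynomial curves. Set $N_0=100dn^2$.

\begin{proposition}\label{p.poly}
Let $d<p<\infty$ and $\nu_0=\min\big\{\frac1{8dnp},\frac12(\frac1d-\frac1p)\big\}$. For every $N\ge N_0$ we have $\mathcal C(R)\lesssim R^{-\nu_0}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t.measure}, assuming Proposition \ref{p.poly}]
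We may suppose that $[\mu]\le1$ and, by Lemma \ref{l.easy}(i), that $R$ is large. Take $\kappa\approx R^{-\nu_0/(2n)}$. Since $\nu_0$ does not depend on $N$, we can fix $N\ge N_0$ so that $R^n\kappa^{N+1}\lesssim R^{-1}$.

On each arc $I_i$ replace $\gamma$ by its Taylor polynomial of degree $N$ at $s_i$. This changes the multiplier of $A_{\gamma,\chi}$ and its $\xi$-derivatives by $O(R\kappa^{N+1})$. By Lemma \ref{l.easy}(i) the error is $O(R^{-1}\|f\|_p)$.

For each $i$ write $f=\sum_{R'}\beta_{R'}(|L_i^TD|)f$, where only $R'\gtrsim\kappa^dR$ occur. Lemma \ref{l.rescale} and the triangle inequality bound the sum over all arcs by a multiple of
$$\kappa^{-d/p}(\kappa^dR)^{-\nu_0}\|f\|_p\le\kappa^{-n}R^{-\nu_0}\|f\|_p\lesssim R^{-\nu_0/2}\|f\|_p.$$
Thus the theorem holds with $\nu=\nu_0/2$.
\end{proof}

\subsection{A decomposition of the measure}

From now on $\gamma\in\mathcal G_N$. The bound \eqref{e.trivial} is attained when $\mu$ is carried by a hyperplane that osculates $\Gamma$, but a hyperplane can do so at only a few values of $s$. The next proposition extends this observation to arbitrary measures.

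\begin{proposition}\label{p.split}
Let $\varepsilon>0$ and $[\mu]\le1$. For every $\kappa$ and $R$ there are Borel sets $Z_i\subset\R^n$, $|i|\le1/\kappa$, such that
\begin{enumerate}
\item[(i)] $\sum_i\mathbf 1_{Z_i}\lesssim1$, with a constant independent of $\kappa$;
\item[(ii)] $\mu(T\setminus Z_i)\le C_\kappa R^\varepsilon|T|^{d/n}$ for every $R$-plank $T$ with direction in $I_i$.
\end{enumerate}
\end{proposition}

The proof uses the following theorem of Bennett, Bez, Flock and Lee \cite[Theorem 1.2]{BBFL}. We have inserted the criterion of \cite{BCCT} for finiteness of the Brascamp--Lieb constant.

\begin{theorem}\label{t.kakeya}
Let $1\le k<n\le m$, and let $V_1,\ldots,V_m$ be $k$-dimensional subspaces of $\R^n$ such that
\begin{equation}\label{e.BL}
\frac1m\sum_{i=1}^m\dim(V\cap V_i)\le\frac kn\dim V\qquad\text{for every subspace }V\subset\R^n.
\end{equation}
Put $b=n/(m(n-k))$. There are neighborhoods $\mathcal V_i$ of $V_i$ in the Grassmannian with the following property. If $\mathbb P_i$ is a finite family, with repetitions allowed, of $\delta$-neighborhoods of translates of elements of $\mathcal V_i$, then for all $\varepsilon>0$ and $0<\delta\le1$,
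$$\int_{[-1,1]^n}\prod_{i=1}^m\Big(\sum_{\Pi\in\mathbb P_i}\mathbf 1_\Pi\Big)^b\le C_\varepsilon\delta^{n-\varepsilon}\prod_{i=1}^m(\#\mathbb P_i)^b.$$
\end{theorem}

As in \cite{BDG}, we apply it to the spaces $V_k(s)=\operatorname{span}\{\Gamma(s),\ldots,\Gamma^{(k-1)}(s)\}$. Fix $m=nd^2N$.

\begin{lemma}\label{l.transverse}
If $u_1,\ldots,u_m\in[-1,1]$ are distinct and $1\le k\le d$, then the spaces $V_k(u_1),\ldots,V_k(u_m)$ satisfy \eqref{e.BL}.
\end{lemma}

\begin{proof}
We may assume that $v=\dim V$ satisfies $0<v<n$. Choose $l=\min(k,n-v)$ independent vectors $\zeta\in V^\perp$. The corresponding polynomials $\Phi_\zeta$ are independent, so their Wronskian is a nonzero polynomial of degree at most $dN$. Away from its zeros, the projection of $V_k(s)$ to $V^\perp$ has rank $l$. At such points
$$\dim(V\cap V_k(s))=\max(0,k+v-n)\le\frac{kv-1}n,$$
because $kv\ge1$ and $(n-k)(n-v)\ge1$. The zeros contribute at most $d^2N/m=1/n$ to the average in \eqref{e.BL}.
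\end{proof}

\begin{lemma}\label{l.multi}
Let $[\mu]\le1$, and let $\mathbb T_1,\ldots,\mathbb T_m$ be finite families of $R$-planks, all with the same sides $\ell_j\in2^{\mathbb Z}$. Suppose that their directions lie in $m$ respective intervals of $[-1,1]$ whose mutual distances are at least $\kappa$. Then
$$\int\prod_{i=1}^m\Big(\sum_{T\in\mathbb T_i}\mathbf 1_T\Big)^{1/m}d\mu\le C_\kappa R^\varepsilon(\ell_0\cdots\ell_d)^{d/n}\prod_{i=1}^m(\#\mathbb T_i)^{1/m}.$$
\end{lemma}

\begin{proof}
Denote the integrand by $W$. For a half-open dyadic cube $Q$ put
$$\mathcal N(Q)=\prod_{i=1}^m\big(\#\{T\in\mathbb T_i:T\cap Q\ne\emptyset\}\big)^{1/m}.$$
Let $1\le k\le d$, let $Q$ have side $\ell_{k-1}$, and let $Q'$ range over its dyadic subcubes of side $\ell_k$. A plank with direction $s$, together with all the $Q'$ it meets, lies in the $O(\ell_k)$-neighborhood of a translate of $V_k(s)$. After rescaling $Q$, Theorem \ref{t.kakeya} therefore gives
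\begin{equation}\label{e.count}
\Big(\sum_{Q'\subset Q}\mathcal N(Q')^{\frac n{n-k}}\Big)^{\frac{n-k}n}\le C_\kappa(\ell_{k-1}/\ell_k)^\varepsilon\mathcal N(Q).
\end{equation}
The constant is uniform. Indeed, the tuples $(V_k(u_i))_i$ with $\gamma\in\mathcal G_N$ and $\kappa$-separated $u_i$ form a compact set. By Lemma \ref{l.transverse}, finitely many of the neighborhoods in Theorem \ref{t.kakeya} cover it. It then suffices to cut each interval of directions into $C_\kappa$ short pieces.

We claim that every dyadic cube $Q$ of side $\ell_k$, $0\le k\le d$, satisfies
\begin{equation}\label{e.claim}
\int_QW\,d\mu\le C_\kappa(\ell_k/\ell_d)^\varepsilon\Big(\prod_{j>k}\ell_j\Big)^{d/n}\mu(Q)^{\frac{k+1}n}\mathcal N(Q).
\end{equation}
This is obvious for $k=d$. To pass from $k$ to $k-1$, use $\mu(Q')\lesssim\ell_k^d$ and H\"older's inequality:
$$\sum_{Q'\subset Q}\mu(Q')^{\frac{k+1}n}\mathcal N(Q')\lesssim\ell_k^{d/n}\mu(Q)^{\frac kn}\Big(\sum_{Q'\subset Q}\mathcal N(Q')^{\frac n{n-k}}\Big)^{\frac{n-k}n}.$$
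Then apply \eqref{e.count}.

Finally, sum \eqref{e.claim} for $k=0$ over all $Q$, using $\mu(Q)^{1/n}\lesssim\ell_0^{d/n}$. Each plank meets $O(1)$ cubes of side $\ell_0$, so H\"older's inequality gives $\sum_Q\mathcal N(Q)\lesssim\prod_i(\#\mathbb T_i)^{1/m}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.split}]
It is enough to obtain (ii) with $R^{(n+1)\varepsilon}$ in place of $R^\varepsilon$. Let $h$ be a power of two with $R^\varepsilon\le h<2R^\varepsilon$. Rounding each side of an $R$-plank up to a power of $h^{-1}$ increases $|T|^{d/n}$ by at most $h^d$, and leaves $O(1)$ possible tuples of sides. So we may fix the sides, and take the union of the resulting sets $Z_i$ at the end. Since an $R$-plank meets $O(1)$ dyadic unit cubes, we may also work separately in each such cube $Q$.

Let $\Theta=C'_\kappa R^\varepsilon(\ell_0\cdots\ell_d)^{d/n}$ with $C_\kappa'$ large. We construct Borel sets $Q=X_0\supset X_1\supset\cdots$. Given $X_l$ and an index $i$, select planks with direction in $I_i$ one at a time. Each must cover a part of $X_l$ of measure greater than $\Theta$ that the earlier ones for this index do not cover. The process stops after at most $\mu(X_l)/\Theta$ steps. If $Y_{l,i}$ is the union of the selected planks, then
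\begin{equation}\label{e.greedy}
\mu\big((T\cap X_l)\setminus Y_{l,i}\big)\le\Theta
\end{equation}
for every plank $T$ with the given sides and with direction in $I_i$.

Let $X_{l+1}$ consist of the points of $X_l$ that belong to at least $3m$ of the sets $Y_{l,i}$. Among any $3m$ of the arcs $I_i$ there are $m$ with mutual distances at least $\kappa$. Apply Lemma \ref{l.multi} to each such $m$-tuple; there are at most $(3/\kappa)^m$ of them. If $C'_\kappa$ is large enough, this gives $\mu(X_{l+1})\le\mu(X_l)/2$. Hence $\mu(X_{l_*})\le R^{-d}\le\Theta$ for some $l_*\lesssim\log R$.

Now set
$$Z_i=\bigcup_{l<l_*}(X_l\setminus X_{l+1})\cap Y_{l,i}.$$
By construction $\sum_i\mathbf 1_{Z_i}<3m$. By \eqref{e.greedy}, $\mu((T\cap Q)\setminus Z_i)\le(l_*+1)\Theta$. The proposition follows.
\end{proof}

For measures that obey the improved bound on planks there is a gain of a power of $R$, even at $p=d$.

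\begin{theorem}\label{t.weighted}
Let $d\le p<\infty$, $N\ge N_0$ and $\gamma\in\mathcal G_N$. Let $\chi$ be supported in an interval $I\subset[-1,1]$, with $\|\chi\|_{C^N}\le1$. Suppose that $\mu(T)\le|T|^{d/n}$ for every $R$-plank $T$ with direction in $I$. If $\hat f$ is supported in $\mathbb A_R$, then
$$\|A_{\gamma,\chi}f\|_{L^p(\mu)}\lesssim R^{-1/(4dnp)}\|f\|_p.$$
\end{theorem}

\begin{proof}[Proof of Proposition \ref{p.poly}, assuming Theorem \ref{t.weighted}]
Normalize $[\mu]$, $\|\chi\|_{C^N}$ and $\|f\|_p$ to be at most $1$. Let $\kappa$ be small, let $R$ be large in terms of $\kappa$, and write $A_i=A_{\gamma,\chi_i}$. Proposition \ref{p.split} with $\varepsilon=1/(8dn)$ gives
$$|A_{\gamma,\chi}f|\lesssim\Big(\sum_i|A_if|^p\Big)^{1/p}+\sum_i|A_if|\,\mathbf 1_{\R^n\setminus Z_i}.$$
Apply Theorem \ref{t.weighted} to the restriction of $(C_\kappa R^\varepsilon)^{-1}\mu$ to $\R^n\setminus Z_i$. It shows that the last sum has $L^p(\mu)$ norm at most $C_\kappa R^{-\nu_0}$.

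For the first term we separate frequencies. Write $\xi=(\xi_1,\xi')$. Choose $\theta$ smooth away from the origin and homogeneous of degree zero, equal to $1$ when $|\xi_1|\le10|\xi'|$ and to $0$ when $|\xi_1|\ge20|\xi'|$. Where $\theta\ne1$ we have $|\xi\cdot\tilde\gamma'(u)|\ge|\xi|/2$ for all $\tilde\gamma\in\mathcal G_N$ and $|u|\le1$. Rescale the arc as in Lemma \ref{l.rescale} and integrate by parts $N$ times. With Lemma \ref{l.easy}(i) this gives
$$\|A_i(1-\theta(L_i^TD))f\|_{L^p(\mu)}\le C_\kappa R^{d-N}.$$
The rest of $f$ is the sum of the functions
$$f_{i,R'}=\theta(L_i^TD)\beta_{R'}(|L_i^TD|)f,\qquad\kappa^dR\lesssim R'\lesssim\kappa R.$$

Let $\xi\ne0$ and $\phi(s)=\xi\cdot\gamma(s)$. If $\theta(L_i^T\xi)\ne0$, then
$$|\phi'(s_i)|\le20d\max_{2\le j\le d}\kappa^{j-1}|\phi^{(j)}(s_i)|.$$
On the other hand, if all complex zeros of the nonzero polynomial $\phi'$ are at distance at least $r$ from $s_i$, then $|\phi^{(j)}(s_i)|\le(N/r)^{j-1}|\phi'(s_i)|$. So $s_i$ lies within $O(\kappa)$ of a zero of $\phi'$, and this happens for $O(1)$ indices $i$. Lemma \ref{l.easy}(ii) now gives $\sum_i\|f_{i,R'}\|_p^p\lesssim1$ for each $R'$.

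Applying Lemma \ref{l.rescale} to each $f_{i,R'}$, we arrive at
$$\mathcal C(R)\le C\kappa^{1-d/p}\sum_{\kappa^dR\lesssim R'\lesssim\kappa R}\mathcal C(R')+C_\kappa R^{-\nu_0},$$
with $C$ independent of $\kappa$. Hence
$$R^{\nu_0}\mathcal C(R)\le C'\kappa^{1-d/p-d\nu_0}\max_{R'<R}\,(R')^{\nu_0}\mathcal C(R')+C_\kappa.$$
The exponent of $\kappa$ is positive, so we can fix $\kappa$ to make the coefficient of the maximum at most $1/2$. Bounded values of $R$ are covered by Lemma \ref{l.easy}(i), and induction on $R$ completes the proof.
\end{proof}

It remains to prove Theorem \ref{t.weighted}.

\section{The weighted estimate}\label{s.weighted}

We will sort the frequencies $\zeta$ according to the way the zeros of $\Phi_\zeta$ cluster. In a range of scales where $k$ zeros stay together, we use decoupling of degree $k$.

\subsection{Decoupling estimates}

Put $q_k=k(k+1)$. The following is the theorem of Bourgain, Demeter and Guth \cite{BDG}, in the form given in \cite{GLYZ}.

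\begin{theorem}\label{t.BDG}
Let $g(v)=(v,v^2/2,\ldots,v^k/k!)$ and let $K$ be a power of two. For each dyadic interval $U\subset[0,1]$ of length $1/K$, let $F_U$ be a Schwartz function on $\R^k$ with Fourier support in
$$\Big\{g(v)+\sum_{j=1}^kb_jg^{(j)}(v):v\in\overline U,\ |b_j|\le BK^{-j}\Big\}.$$
Then $\|\sum_UF_U\|_{q_k}\le C_{k,B,\varepsilon}K^\varepsilon(\sum_U\|F_U\|_{q_k}^2)^{1/2}$ for every $\varepsilon>0$.
\end{theorem}

An arbitrary constant $B$ is allowed here because one can split the intervals into $O(1)$ well separated families and enlarge them. The next lemma is a version of the decoupling inequality for cones in \cite{BGHS2}. We include its derivation, which is the iteration of \cite{PS}.

\begin{lemma}\label{l.cone}
Let $1\le k\le d$, and let $\zeta\mapsto P_\zeta$ be a linear map from $\R^n$ to the real polynomials of degree at most $N$. Assume that the functionals $\zeta\mapsto P_\zeta^{(j)}(u)$, $0\le j\le d$, are independent for each $u\in[0,1]$. Let $M$ be a power of two. For each dyadic interval $J\subset[0,1]$ of length $1/M$ choose $u_J\in J$, and let $\Omega_J$ be the set of $\zeta$ such that
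$$|P_\zeta^{(k)}(u_J)|\ge1/B,\qquad|P_\zeta^{(j)}(u_J)|\le BM^{-(k-j)_+}\quad\text{for all }j\ge0.$$
If $F_J$ is a Schwartz function with Fourier support in $\Omega_J$, then
$$\Big\|\sum_JF_J\Big\|_{q_k}\lesssim M^\varepsilon\Big(\sum_J\|F_J\|_{q_k}^2\Big)^{1/2}.$$
The constant does not depend on the map $\zeta\mapsto P_\zeta$.
\end{lemma}

\begin{proof}
Let $K$ be a large power of two, independent of $M$. We may assume that $M\ge K^k$ and, at a cost depending on $K$, that all the $J$ lie in one dyadic interval $U_0$ of length $K^{-k}$.

For $\zeta\in\Omega_J$ all derivatives of $P_\zeta$ are $O(1)$ on $[0,1]$, so $P_\zeta^{(k)}$ varies by $O(K^{-k})$ on $U_0$. Fix $u_0\in U_0$ and apply a smooth partition of unity of width $K^{-k}$ in the linear functional $P_\zeta^{(k)}(u_0)$. Its pieces are bounded multipliers on $L^{q_k}$. So, again at a cost depending on $K$, we may assume that $P_\zeta^{(k)}=c+O(K^{-k})$ on $U_0$ for a fixed $c$ with $|c|\approx1$.

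Let $U\subset U_0$ be a dyadic interval with left endpoint $a$ and length $\sigma\ge K/M$. Define a surjective linear map $\pi:\R^n\to\R^k$ by
$$(\pi\zeta)_i=c^{-1}(-\sigma)^{-i}P_\zeta^{(k-i)}(a),\qquad1\le i\le k.$$
Suppose that $\zeta$ is in the Fourier support of $F_J$, where $J\subset U$, and write $u_J=a+\sigma v$. Taylor expansion about $u_J$ gives
$$(\pi\zeta)_i=\sum_{j\le i}b_j\frac{v^{i-j}}{(i-j)!},\qquad b_j=c^{-1}(-\sigma)^{-j}P_\zeta^{(k-j)}(u_J).$$
Here $b_0=1+O(K^{-k})$. We have $|b_j|\lesssim(\sigma M)^{-j}\le K^{-j}$ for $j>0$, and $|b_j|\lesssim\sigma\le K^{-k}$ for $j<0$. Therefore
$$\pi\zeta=g(v)+\sum_{j=1}^kO(K^{-j})g^{(j)}(v),$$
with constants independent of $K$.

Write $F_U=\sum_{J\subset U}F_J$. Apply Theorem \ref{t.BDG} on the translates of the range of $\pi^T$, and use Minkowski's inequality. If $K$ is large enough, this yields
$$\|F_U\|_{q_k}\le K^\varepsilon\Big(\sum_{U'\subset U,\ |U'|=\sigma/K}\|F_{U'}\|_{q_k}^2\Big)^{1/2}.$$
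Iterate until the intervals are shorter than $K/M$, and finish with the triangle inequality.
\end{proof}

We now introduce weights. For $1\le k\le d$ set
$$\alpha_k=\frac{(q_k-d)_+}{q_k-1},\qquad
e_k=\begin{cases}(1-\alpha_k)(q_k/2-1),&q_k>d,\\ d-1-q_k/2,&q_k\le d.\end{cases}$$
With $\alpha_{d+1}=1$ we have $0=\alpha_1\le\alpha_2\le\cdots\le\alpha_{d+1}$.

\begin{lemma}\label{l.wdec}
In the setting of Lemma \ref{l.cone}, suppose that $F_J=K_J*F_J$, where $K_J$ is a Schwartz function with Fourier support in $\Omega_J$. Suppose also that $|K_J|\lesssim\omega_J$, where $\omega_J$ is even and positive and $\|\omega_J\|_1\lesssim1$. Then for every positive bounded function $w$,
$$\int\Big|\sum_JF_J\Big|^dw^{\alpha_k}\lesssim M^{e_k+\varepsilon}\sum_J\int|F_J|^d(w*\omega_J)^{\alpha_k}.$$
\end{lemma}

\begin{proof}
Write $q=q_k$ and consider the operator $\mathcal T(G_J)=\sum_JK_J*G_J$. By Lemma \ref{l.cone} and H\"older's inequality,
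\begin{equation}\label{e.Lq}
\|\mathcal T(G_J)\|_q^q\lesssim M^{q/2-1+\varepsilon}\sum_J\|G_J\|_q^q.
\end{equation}
If $q\le d$, interpolate this with the bound $\|\mathcal T(G_J)\|_\infty\lesssim M\max_J\|G_J\|_\infty$. If $q>d$, use instead
$$\int|\mathcal T(G_J)|\,w\lesssim\sum_J\int|G_J|\,(w*\omega_J),$$
together with interpolation with change of measure \cite{StW}. If $1/d=1-\vartheta+\vartheta/q$, then $d(1-\vartheta)=\alpha_k$ and $d\vartheta/q=1-\alpha_k$. So the weights appear to the power $\alpha_k$, and the constant in \eqref{e.Lq} appears to the power $1-\alpha_k$.
\end{proof}

The loss $e_k$ will be offset by the smallness of the averaged weights, through the following inequality.

\begin{lemma}\label{l.numbers}
For $1\le k\le d$ we have $\displaystyle e_k-\frac{\alpha_kq_k}{2n}\le d-k-\frac1{2n}$.
\end{lemma}

\begin{proof}
If $q_k\le d$, this follows from $q_k/2\ge k$. If $q_k>d$, then $e_k\le(d-1)/2$ and $\alpha_kq_k\ge q_k-d$. So the left side is at most
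$$\frac{d^2+d-1-q_k}{2n}=\frac{(d-k)(d+k+1)-1}{2n},$$
and $d+k+1\le2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.weighted}]
The hypothesis implies that $\mu$ gives mass $O(1)$ to unit balls. We may assume that $\mu\ne0$ and, by Lemma \ref{l.easy}(i), that $R$ is large. Let $\varepsilon=1/(100dn)$, so that $\varepsilon N\ge n$, and let $h$ be a power of two with $R^\varepsilon\le h<2R^\varepsilon$. We write $\phi(s)=\xi\cdot\gamma(s)$.

For a tuple $\Lambda=(\Lambda_1,\ldots,\Lambda_d)$ with $\Lambda_j\in\{1,2,4,\ldots\}$ put
$$b_\Lambda(s,\xi)=\prod_{j=1}^d\beta_{\Lambda_j}(\phi^{(j)}(s)).$$
These symbols sum to $1$. Since the linear forms $\xi\mapsto\phi^{(j)}(s)$ are independent, the kernel of $b_\Lambda(s,D)$ has $L^1$ norm $O(1)$. Only the $O((\log R)^d)$ tuples with $\max_j\Lambda_j\approx R$ contribute to $A_{\gamma,\chi}f$. Call $\Lambda$ \emph{stationary} if $\Lambda_j>(\Lambda_1/h)^j$ for some $j\ge2$.

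\smallskip
\emph{The nonstationary part.} Fix $\Lambda_1$ and put $r=h/\Lambda_1$. Nonstationary tuples with this first entry exist only if $r\le1$, and their symbols add up to
$$b(s,\xi)=\beta_{\Lambda_1}(\phi'(s))\prod_{j=2}^d\eta(r^j\phi^{(j)}(s)).$$
If $|\xi|\approx R$ and $b\ne0$, then $R\lesssim\max(\Lambda_1,r^{-d})$. As $h\le R^{1/2}$, this forces $R\lesssim r^{-d}$. Hence on this set $|\phi'|\ge h/(2r)$ and $|\phi^{(j)}|\lesssim r^{-j}$ for all $j\ge2$, and so $|\partial_s^jb|\lesssim r^{-j}$.

Each integration by parts in $\int e^{-it\phi}b\chi\,ds$ therefore gains a factor $h^{-1}$ for $1\le t\le2$. Derivatives in $\xi$ produce amplitudes with the same bounds. By Lemma \ref{l.easy}(i), the nonstationary tuples together contribute $O(R^dh^{-N}\log R)\|f\|_p$, which is acceptable.

From now on we fix a stationary tuple with $\max_j\Lambda_j\approx R$. Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $[1,2]$ and $\hat\psi$ supported in $[-1,1]$. For an interval $J\subset[-1,1]$ let
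$$F_J(x,t)=\psi(t)\int_J\big(b_\Lambda(s,D)f\big)(x-t\gamma(s))\chi(s)\,ds,\qquad F=F_{[-1,1]}.$$
We will prove that for every Schwartz function $f$,
\begin{equation}\label{e.goal}
\int|F|^d\,d\mu\lesssim R^{-1/(3dn)}\|f\|_d^d.
\end{equation}
Interpolating with $\|F\|_\infty\lesssim\|f\|_\infty$ and summing over $\Lambda$ then gives the theorem.

\smallskip
\emph{The scales.} Let $\Lambda_0=1$ and $H(\sigma)=\max_{0\le j\le d}\Lambda_j\sigma^j$. The function $\log H$ is convex in $\log\sigma$. So there are numbers
$$\min_{j\ge1}\Lambda_j^{-1/j}=r_0\le r_1\le\cdots\le r_d=1$$
such that $H(r_0)=1$ and $H(\sigma)=\Lambda_k\sigma^k$ for $r_{k-1}<\sigma\le r_k$. Some of these ranges may be empty. Let $\sigma_k\in2^{\mathbb Z}$ satisfy $r_k/2<\sigma_k\le r_k$, and put $M_k=\sigma_k/\sigma_{k-1}$. Then
\begin{equation}\label{e.scales}
\sigma_l=\prod_{i>l}M_i^{-1},\qquad H(\sigma_l)\approx R\prod_{i>l}M_i^{-i},\qquad\prod_{i=1}^dM_i^i\approx R.
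\end{equation}
In particular $\sigma_0\lesssim R^{-1/d}$.

Below, $J$ ranges over the dyadic subintervals of $[-1,1]$ that meet $I$, and we fix $s_J\in J\cap I$. If $\zeta$ is in the Fourier support of $F_J$, then there is $s\in\overline J$ such that
\begin{equation}\label{e.support}
|\Phi_\zeta^{(j)}(s)|\le2\Lambda_j\quad(0\le j\le d),\qquad|\Phi_\zeta^{(j)}(s)|\ge\Lambda_j/2\quad\text{if }\Lambda_j>1.
\end{equation}
Thus $|\zeta|\lesssim R$, and the higher derivatives of $\Phi_\zeta$ are $O(R)$. Since $H(\sigma)\gtrsim R\sigma^d$ for $\sigma\le1$, Taylor's formula gives
\begin{equation}\label{e.taylor}
\sup_J|\Phi_\zeta^{(j)}|\lesssim\sigma^{-j}H(\sigma)\qquad\text{for all }j\ge0\text{ and }|J|\le\sigma\le1.
\end{equation}

\smallskip
\emph{The iteration.} Set $E_k=R\prod_{i>k}M_i^{-q_i/(2n)}$. For $k=d,d-1,\ldots,0$ and $|J|=\sigma_k$ we construct weights of the form
\begin{equation}\label{e.weights}
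w_{k,J}=\mu*\varrho_{k,J},\qquad\varrho_{k,J}>0,\qquad\|\varrho_{k,J}\|_1\lesssim1,\qquad\|w_{k,J}\|_\infty\lesssim E_k.
\end{equation}
They will have the property that the sums $S_k=\sum_{|J|=\sigma_k}\int|F_J|^dw_{k,J}^{\alpha_{k+1}}$ satisfy
\begin{equation}\label{e.step}
\int|F|^d\,d\mu\lesssim S_d,\qquad S_k\lesssim E_k^{\alpha_{k+1}-\alpha_k}M_k^{e_k+\varepsilon}S_{k-1}\quad(1\le k\le d).
\end{equation}

To begin, let $w_{d,J}=\mu*\omega_T$, where $T$ has direction $s_J$ and all sides equal to $1/R$. By \eqref{e.omega}, $\|w_{d,J}\|_\infty\lesssim R=E_d$. Since $F_J$ has Fourier support in $|\zeta|\lesssim R$, we have $|F_J|^d\lesssim|F_J|^d*\omega_T$. This gives the first inequality in \eqref{e.step}.

Suppose that the weights at level $k\ge1$ have been constructed. Because $\alpha_k\le\alpha_{k+1}$,
\begin{equation}\label{e.peel}
S_k\lesssim E_k^{\alpha_{k+1}-\alpha_k}\sum_{|U|=\sigma_k}\int|F_U|^dw_{k,U}^{\alpha_k}.
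\end{equation}
Fix $U$ and let $J$ range over its dyadic subintervals of length $\sigma_{k-1}$. If $M_k$ is less than a large constant $C_*$, take $w_{k-1,J}=w_{k,U}$ and use H\"older's inequality. This suffices, since then $E_{k-1}\approx E_k$.

If $M_k\ge C_*$, put
$$\lambda_j=R\prod_{i\ge k}M_i^{-(i-j)_+},\qquad0\le j\le d.$$
By \eqref{e.scales}, $1\lesssim\lambda_0\le\cdots\le\lambda_d=R$ and $(\lambda_0\cdots\lambda_d)^{1/n}=E_{k-1}$. Moreover,
\begin{equation}\label{e.lambda}
\lambda_j=\lambda_k\sigma_{k-1}^{k-j}\quad(j\le k),\qquad\lambda_j\le\lambda_k\sigma_k^{k-j}\quad(j\ge k).
\end{equation}

Let $\zeta$ be in the Fourier support of $F_J$. Using \eqref{e.taylor} with $\sigma=\sigma_l$, $l=\max(j,k-1)$, we get $|\Phi_\zeta^{(j)}(s_J)|\lesssim\lambda_j$ for $0\le j\le d$. Since $r_{k-1}<r_k$, we also have $\Lambda_k\approx\lambda_k$ and $\Lambda_k\ge r_{k-1}^{-k}>1$. By \eqref{e.taylor} with $j=k+1$ and $\sigma=\sigma_k$, the function $\Phi_\zeta^{(k)}$ varies by $O(\Lambda_k/M_k)$ on $J$. For large $C_*$, \eqref{e.support} therefore gives $|\Phi_\zeta^{(k)}(s_J)|\gtrsim\lambda_k$.

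It follows that $F_J=K_J*F_J$, where $K_J$ is the kernel of the multiplier
$$\Big(1-\eta\big(C\Phi_\zeta^{(k)}(s_J)/\lambda_k\big)\Big)\prod_{j=0}^d\eta\big(\Phi_\zeta^{(j)}(s_J)/(C\lambda_j)\big)$$
and $C$ is a large constant. A linear change of variables shows that $|K_J|\lesssim\omega_{T_J}$, where $T_J$ has direction $s_J$ and sides $1/\lambda_j$. Let $a$ be the left endpoint of $U$, and set
$$P_\zeta(u)=\frac{\Phi_\zeta(a+\sigma_ku)}{\lambda_k\sigma_k^k},\qquad u_J=\frac{s_J-a}{\sigma_k}.$$
By \eqref{e.lambda}, the Fourier support of $K_J$ satisfies the conditions of Lemma \ref{l.cone} with $M=M_k$. For the derivatives of order $j>d$ we use here that $|\zeta|\lesssim\lambda_d$. Lemma \ref{l.wdec} now gives
$$\int|F_U|^dw_{k,U}^{\alpha_k}\lesssim M_k^{e_k+\varepsilon}\sum_{J\subset U}\int|F_J|^dw_{k-1,J}^{\alpha_k},\qquad w_{k-1,J}=w_{k,U}*\omega_{T_J}.$$

Every translate of $T_J$ is covered by $O(1)$ $R$-planks of comparable volume with direction $s_J\in I$. So the hypothesis on $\mu$ and \eqref{e.omega} yield
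$$\|w_{k-1,J}\|_\infty\le\|\varrho_{k,U}\|_1\|\mu*\omega_{T_J}\|_\infty\lesssim|T_J|^{-1/n}\approx E_{k-1}.$$
Together with \eqref{e.peel}, this proves \eqref{e.weights} and \eqref{e.step}.

We multiply the inequalities \eqref{e.step}. As $\alpha_1=0$ and $\alpha_{d+1}=1$, the exponents telescope:
$$\prod_{k=1}^dE_k^{\alpha_{k+1}-\alpha_k}=R\prod_{k=1}^dM_k^{-\alpha_kq_k/(2n)}.$$
Also, $S_0$ contains no weight. By Lemma \ref{l.numbers} and \eqref{e.scales},
\begin{equation}\label{e.decoupled}
\int|F|^d\,d\mu\lesssim R\prod_{k=1}^dM_k^{d-k-\frac1{2n}+\varepsilon}\,S_0\approx\sigma_0^{-d+\frac1{2n}-\varepsilon}\sum_{|J|=\sigma_0}\|F_J\|_d^d.
\end{equation}

\smallskip
\emph{The finest scale.} We have $\Lambda_1\le1/r_0$. Since $\Lambda$ is stationary, there is $k\ge2$ with $\Lambda_k\ge(hr_0)^{-k}>1$. For fixed $\xi$, the set where $|\phi^{(k)}|\ge\Lambda_k/2$ consists of $O(1)$ intervals. On each of them we apply to $\phi'$ the sublevel set estimate \cite{CCW}: if $|g^{(l)}|\ge\lambda$ on an interval, then $|g|\le a$ only on a subset of measure at most $C_l(a/\lambda)^{1/l}$. We obtain
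$$|\{s\in[-1,1]:b_\Lambda(s,\xi)\ne0\}|\lesssim(\Lambda_1/\Lambda_k)^{1/(k-1)}\lesssim h^2\sigma_0.$$

By the Cauchy--Schwarz inequality in $s$ and Plancherel's theorem in $x$,
$$\sum_{|J|=\sigma_0}\|F_J\|_2^2\lesssim h^2\sigma_0^2\|f\|_2^2.$$
We also have $\|F_J\|_\infty\lesssim\sigma_0\|f\|_\infty$. Interpolation gives $\sum_J\|F_J\|_d^d\lesssim h^2\sigma_0^d\|f\|_d^d$. Inserting this in \eqref{e.decoupled} and using $\sigma_0\lesssim R^{-1/d}$, we conclude that
$$\int|F|^d\,d\mu\lesssim h^2\sigma_0^{\frac1{2n}-\varepsilon}\|f\|_d^d\lesssim R^{3\varepsilon-\frac1{2dn}}\|f\|_d^d.$$
This implies \eqref{e.goal}. Theorem \ref{t.weighted} is proved, and with it Theorems \ref{t.main}, \ref{t.two} and \ref{t.type}.
\end{proof}

\end{document}
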